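# Random homomorphisms from Fuchsian groups onto classical groups of large rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the 2005 conjecture of Liebeck and Shalev that a random homomorphism from any Fuchsian group to a finite simple classical group of large rank is almost surely surjective. There is no restriction on the field. In particular, every hyperbolic triangle group maps onto all finite simple classical groups of sufficiently large rank.

## 1. Introduction

A *Fuchsian group* is a group
$$\Gamma=\langle y_1,\dots,y_v,x_1,\dots,x_d\mid x_i^{m_i}=1,\ r=1\rangle,\qquad \mu:=v-2+\sum_i(1-1/m_i)>0,$$
where $r=[y_1,y_2]\cdots[y_{v-1},y_v]\,x_1\cdots x_d$ (oriented case) or $r=y_1^2\cdots y_v^2\,x_1\cdots x_d$ (non-oriented case). We allow $2\le m_i\le\infty$, so free products of cyclic groups are included.

Let $S$ be one of the simple groups $PSL_n(q)$, $PSU_n(q)$, $PSp_n(q)$, $P\Omega_n^{\epsilon}(q)$. Put $X_m=\{x\in S:x^m=1\}$ and $X_\infty=S$.

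Liebeck and Shalev [LS1, p. 323] (see also [Bu, Conjecture 2.14]) conjectured that, if the rank of $S$ is large in terms of $\Gamma$, then a random homomorphism $\Gamma\to S$ is onto with probability tending to $1$ as $|S|\to\infty$. We prove this.

**Theorem 1.** *For every Fuchsian group $\Gamma$ and $\varepsilon>0$ there is $N$ such that, for all $n\ge N$ and all $q$, a uniformly random homomorphism $\Gamma\to S$ fails to be surjective with probability at most $q^{-(\mu-\varepsilon)n}$.*

Thus $\Gamma$ maps onto every finite simple classical group of sufficiently large rank. This is the analogue of Higman's conjecture on alternating quotients [Ev].

**Theorem 2.** *Put $E=|S|^{v-1}\prod_i|X_{m_i}|$. For $n\ge N(\Gamma)$ and all $q$,*
$$\bigl|\,|\mathrm{Hom}(\Gamma,S)|/E-1\,\bigr|\le q^{-\mu n/3}.$$

**Theorem 3.** *For $n\ge N(m,\varepsilon)$, all $q$ and all $\chi\in\mathrm{Irr}(S)$,*
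$$\Bigl|\frac1{|X_m|}\sum_{x\in X_m}\chi(x)\Bigr|\le\chi(1)^{1/m+\varepsilon}.$$

Theorem 3 is an averaged analogue of the Fomin–Lulov bound for symmetric groups. The characteristic may divide $m$.

### Previous results

- Liebeck and Shalev [LS1] proved the conjecture for genus at least 2 (at least 3 if non-oriented), that is, for $v\ge3$.
- For smaller genus, Liebeck, Shalev and Tiep [LST] proved it for $SL_n(q)$ when $\mu>\max(2,1+\sum1/m_i)$, $n$ is large and fixed, and $q\to\infty$ with $q\equiv1\pmod{m_i}$. They have similar results for symplectic and orthogonal groups when all $m_i$ are odd. This covers no triangle group and no fixed field.
- Larsen, Taylor and Tiep [LTT] proved a version of Theorem 2 for $GL_n(q)$. It requires $q$ large and prime to the $m_i$, and $\Gamma$ cocompact, oriented and outside a list of 32 groups.
- Epimorphisms were constructed from the $(2,3,7)$ group onto many classical groups of large rank [LuT], and from triangle groups for suitable $q$ [LLM].
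- Building on [BLST], character bounds with exponent near $1/m$ were known for certain semisimple elements and large $q$ [LST, LTT]. The bound in [LT] holds for all elements and all $q$, but its exponent is too large for our purpose.

### Method

Marion [Ma], completing work of Lawther [La], uses Jordan decomposition to compute the dimension of $\{x:x^m=1\}$ in a simple algebraic group. For classical groups, the eigenvalues and Jordan blocks of $x$ together fill $m$ slots, however $m$ splits into its $p$-part and $p'$-part. The centralizer is smallest when the slots are filled evenly. Marion deduces non-generation results for triangle groups.

We apply the same count inside each block of a partition attached to an irreducible character (Proposition 4). This turns the dimension estimate into a character estimate with error $|S|^{o(1)}$. The tensor-power trick of [GLT1, LT] then removes the error. Finally, as in [LS1], we count homomorphisms into maximal subgroups. The bounds quoted for those subgroups depend on the classification of finite simple groups.

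## 2. Notation and quoted results

Write $a\lesssim b$ if $a\le q^{o(n^2)}b$ as $n\to\infty$, uniformly in $q$ and in the elements, characters and subgroups involved. Write $a\approx b$ if $a\lesssim b\lesssim a$. The meaning is unchanged for classical groups of dimension $\Theta(n)$ over fields of size $q^{\Theta(1)}$. Throughout, $n$ is large.

Let $\mathrm{cl}(H)$ be the number of conjugacy classes of $H$. Let $\nu(\Theta)$ be the number of irreducible constituents of a character $\Theta$, with multiplicity, so that $\nu(\Theta)\le\langle\Theta,\Theta\rangle$. Put $\chi[f]=\sum_x f(x)\chi(x)$ and $\chi[X]=\sum_{x\in X}\chi(x)$.

For class functions $f_i$ on a finite group $H$, Frobenius' formula [LS1, Proposition 3.2] gives
$$\sum_{(y,x):\,r=1}\ \prod_i f_i(x_i)=|H|^{v-1}\sum_{\chi\in\mathrm{Irr}H}\iota(\chi)\frac{\prod_i\chi[f_i]}{\chi(1)^{v+d-2}},\qquad|\iota(\chi)|\le1,\quad\iota(1_H)=1.\tag{1}$$

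Let $\mathbf G$ be $GL_n$, or the identity component of the group of similitudes of a symplectic or orthogonal space of dimension $n$ (with $q$ odd if $n$ is odd). It has connected centre. Let $F$ be a Frobenius map for an $\mathbb F_q$-structure, and put $G=\mathbf G^F$. Every $S$ is $G'/Z(G')$ for such a $G$. Let $W$ be the Weyl group. Define $s(\chi)$ by $\chi(1)=|G|^{s(\chi)}$.

The *profile* $\pi(g)$ of $g\in\mathbf G$ is the probability vector with entries
$$\tfrac1n\bigl(\dim\ker(g-\zeta)^j-\dim\ker(g-\zeta)^{j-1}\bigr),\qquad\zeta\in\overline{\mathbb F}_q,\ j\ge1.$$
For a vector or matrix, $\|\cdot\|^2$ is the sum of the squares of the entries.

**(A) Orders** [Ca, FG, LSe]. A connected linear algebraic group $\mathbf H$ of rank $O(n)$ has $|\mathbf H^F|\approx q^{\dim\mathbf H}$, and $\mathrm{cl}(\mathbf H^F)\lesssim1$ if it is reductive. Centralizers in classical similitude groups and their projective quotients have $2^{O(n)}$ components. The centralizer dimension formulas give, in every characteristic,
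$$|C_G(g)|\approx|G|^{\|\pi(g)\|^2}.$$

**(B) Uniform functions.** A class function is *uniform* if it is a linear combination of Deligne–Lusztig characters. Let $\chi^\sharp$ be the orthogonal projection of $\chi$ onto the uniform functions. For every $F$-stable class $\mathbf O$ of $\mathbf G$, the indicator function of $\mathbf O^F$ is uniform [G1, Theorem 2.14].

**(C) Families** [Lu1, 4.23, 4.26; GM]. Let $\mathbf T$ be an $F$-stable maximal torus with character lattice $\mathfrak X$, and put $T_w=\mathbf T^{wF}$. Fix an embedding $\overline{\mathbb F}_q^\times\to\mathbb C^\times$. The characters of $T_w$ correspond to the $wF$-fixed elements $\tau\in(\mathfrak X\otimes\mathbb Q)/\mathfrak X$: if $\xi$ lifts $\tau$, then $\theta_{w,\tau}$ is the restriction of $\xi\circ wF-\xi$. The stabilizer $W_\tau$ is the Weyl group of $\Phi_\tau=\{\alpha:\langle\xi,\alpha^\vee\rangle\in\mathbb Z\}$.

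Suppose $w_1F$ fixes $\tau$. For $w_1F$-stable $\phi\in\mathrm{Irr}(W_\tau)$, with an extension $\tilde\phi$, put
$$R_{\tau,\phi}=|W_\tau|^{-1}\sum_{w\in W_\tau w_1}\tilde\phi(wF)\,R_{T_w}(\theta_{w,\tau}).$$
These functions span the uniform functions. The set $\mathrm{Irr}(G)$ is partitioned into families, and each $R_{\tau,\phi}$ lies in the span of one family. Every member $\chi$ of that family satisfies
$$\chi(1)\approx|G|^{1/2}q^{-\mathbf a(\phi\otimes\mathrm{sgn})}\ \ge\ |G|^{1/2}q^{-\mathbf b(\phi\otimes\mathrm{sgn})},\tag2$$
where $\mathbf a\le\mathbf b$ are Lusztig's invariants. This is uniform in $q$. Indeed, the degree polynomial is a constant in $[1/|W|,1]$, times a power of $q$, times $O(n\log n)$ cyclotomic polynomials, each within a factor 4 of its leading term.

**(D) Green functions** ([Lu2, §24], [Sh]; see [G2, §2] for the statement for all $p$ and $q$). Let $Q_w$ be the Green functions of a connected reductive group with Weyl group $W_0$. For $F$-stable $\phi\in\mathrm{Irr}(W_0)$ put $Q_\phi=|W_0|^{-1}\sum_w\tilde\phi(wF)Q_w$. Let $\mathbf O_\phi$ be the unipotent class given by the Springer correspondence, the trivial character giving the regular class. Then $Q_\phi$ is supported on $\overline{\mathbf O}_\phi$. The restrictions $Y_\phi$ of $Q_\phi$ to $\mathbf O_\phi^F$, extended by zero, form a basis of the span of the $Q_w$.

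**(E)** [GLT1, Theorem 1.3]. For every $\varepsilon>0$ there is $\delta_0>0$ such that $|C_S(g)|\le|S|^{\delta_0}$ implies $|\chi(g)|\le\chi(1)^\varepsilon$ for all $\chi\in\mathrm{Irr}(S)$.

**(F)** [LS2, Theorem 1.2]. For fixed $\varepsilon>0$ and large $n$, $\sum_{\chi\in\mathrm{Irr}S}\chi(1)^{-\varepsilon}\le2$. Also, nontrivial irreducible characters of $S$ have degree at least $q^{n/2-1}$, and proper subgroups have index at least $q^{n-3}$ [KL, §§5.2–5.3].

## 3. The character estimate

**Proposition 4.** *Let $\chi\in\mathrm{Irr}(G)$ and $g\in G$, with $\chi^\sharp(g)\ne0$. There is a nonnegative matrix $z$, with column sums $\pi(g)$ and row sums $\lambda$, such that*
$$\|\lambda\|^2\ge1-2s(\chi)-o(1),\qquad|\chi^\sharp(g)|^2\lesssim|C_G(g)|\,|G|^{-\|z\|^2}.$$

*Proof.* Let $g=g_su$ be the Jordan decomposition, and put $\mathbf C=C_{\mathbf G}(g_s)^\circ$. Take $\mathbf T$ maximally split in $\mathbf C$. Let $\Phi_C$ and $W_C$ be the root system and Weyl group of $\mathbf C$.

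**Step 1: partitions attached to Weyl group characters.** Let $e_1,\dots,e_n$ be the weights of the natural module. In the symplectic and orthogonal cases the form pairs the indices, $a\leftrightarrow a'$, and we consider only partitions of $\{1,\dots,n\}$ whose blocks are permuted by this pairing.

For a partition $\mathcal A$, let $\Phi(\mathcal A)$ consist of the roots $e_a-e_b$ with $a\ne b$ in the same block. When there is a pairing, we also require $a,b,a',b'$ to be distinct. Let $W(\mathcal A)$ be the Weyl group of $\Phi(\mathcal A)$, and let $\lambda(\mathcal A)$ be the vector of block sizes divided by $n$. Counting roots gives
$$q^{|\Phi(\mathcal A)|}\approx|G|^{\|\lambda(\mathcal A)\|^2}.\tag3$$

A reflection subgroup $W_0\le W$ is a product of groups of types $S_k$, $B_k$, $D_k$ acting on disjoint sets of coordinates. A character $\phi\in\mathrm{Irr}(W_0)$ is labelled by a partition for each factor $S_k$ and a bipartition for each other factor.

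Define $\mathcal A(\phi)$ by subdividing the coordinates of each factor according to the rows of its label. A row of length $l$ for $S_k$ gives a block of size $l$, together with its paired block. A row of length $l$ for $B_k$ or $D_k$ gives a self-paired block of size $2l$, and hence a subgroup $D_l$. An index $a=a'$ may stand alone or join any self-paired block. Then $W(\mathcal A(\phi))\le W_0$, and
$$\phi\text{ has a nonzero }W(\mathcal A(\phi))\text{-fixed vector},\qquad\mathbf b(\phi\otimes\mathrm{sgn})\le\tfrac12|\Phi(\mathcal A(\phi))|+n.\tag4$$

The first assertion is Young's rule. It holds for both halves of a split character of $D_k$, since a sign change interchanges them and normalizes $W(\mathcal A(\phi))$. The second follows from the formulas for $\mathbf b$ [Ca, §11.4]. Namely, $\mathbf b(\phi\otimes\mathrm{sgn})$ equals $\sum\binom l2$ for $S_k$, and is at most $\sum l(l-1)+k$ for $B_k$ and $D_k$, the sums being over the rows of $\phi$.

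**Step 2: if $\psi\in\mathrm{Irr}(W_C)$ and $\mathbf O_\psi\subseteq\overline{u^{\mathbf C}}$, then $\lambda(\mathcal A(\psi\otimes\mathrm{sgn}))$ majorizes $\pi(g)$.** Here an index $a=a'$ joins the largest block of its eigenspace.

First suppose that $\psi$ has a nonzero vector fixed by the Weyl group of a Levi subgroup $\mathbf L$ of $\mathbf C$. We claim that $\overline{\mathbf O}_\psi$ contains a regular unipotent element $u_L$ of $\mathbf L$. This is a geometric statement, so we may use a split Frobenius map. The Harish-Chandra restriction of $Q_\psi$ is $Q_{\mathrm{Res}\,\psi}$. Green functions equal 1 at regular unipotent elements, so its value at $u_L$ is the dimension of the fixed space, which is nonzero. Thus $\overline{\mathbf O}_\psi$ meets $u_L\mathbf U$, where $\mathbf L\mathbf U$ is a parabolic subgroup. Contracting $\mathbf U$ by a central cocharacter of $\mathbf L$ proves the claim.

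Now treat each eigenspace of $g_s$ separately.

- For a factor $GL_k$ with label $\alpha$, take $\mathbf L=\prod GL_{\alpha_i}$.
- For a symplectic or orthogonal factor with label $(\alpha,\beta)$, take $\mathbf L=\prod GL_{\alpha_i+\beta_i}$. The fixed vector exists because the restriction of $(\alpha,\beta)$ to $S_k$ is $\mathrm{Ind}(\alpha\boxtimes\beta)$, which contains $\alpha+\beta$. For a split character of $D_k$, conjugate $\mathbf L$ by a sign change if necessary.

The Jordan type of $u_L$ is then dominated by that of $u$. In the first case it is $\alpha$. In the second it has each part $\alpha_i+\beta_i$ twice, with an extra part 1 in odd dimension. Its transpose is the list of block sizes of $\mathcal A(\psi\otimes\mathrm{sgn})$ on this eigenspace. Transposition reverses dominance, and Step 2 follows.

**Step 3: a formula for $\chi^\sharp(g)$.** We have $\chi^\sharp=|G|^{-1}\sum_{(T,\theta)}|T|\langle\chi,R_T\theta\rangle R_T\theta$. The Deligne–Lusztig character formula [Ca, 7.2.8] therefore gives
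$$\chi^\sharp(g)=\frac1{|W_C|}\sum_\tau\ \sum_{\substack{w\in W_C\\ wF\text{ fixes }\tau}}\theta_{w,\tau}(g_s)\,\frac{c(w)\,h_\tau(w)}{|T_w|},\tag5$$
where $c(w)=|T_w|\,Q_w^{\mathbf C}(u)$ and $h_\tau(w)=\langle\chi,R_{T_w}(\theta_{w,\tau})\rangle$.

The sum has $\lesssim1$ terms. Deligne–Lusztig characters have squared norm at most $|W|$. Hence $|h_\tau(w)|\lesssim1$ and $|c(w)|\lesssim|C_G(g)|^{1/2}$.

The function $h_\tau$ is a combination of those $\tilde\phi(wF)$ for which $\langle\chi,R_{\tau,\phi}\rangle\ne0$. By (2)–(4), these $\phi$ satisfy
$$\|\lambda(\mathcal A(\phi))\|^2\ge1-2s(\chi)-o(1).\tag6$$

The function $c$ is a combination of the $\tilde\psi(wF)$ with $\psi$ as in Step 2. To see this, put $f=|W_C|^{-1}\sum_w c(w)Q_w$. By the orthogonality relations [Ca, 7.6.2], $f$ represents evaluation at $u$ on the span of the Green functions. Functions $Y_\psi$ supported on different classes are orthogonal, so $f$ is a combination of the $Y_\psi$ with $\mathbf O_\psi=u^{\mathbf C}$. By the triangularity in (D), $f$ is a combination of the $Q_\psi$ with $\mathbf O_\psi\subseteq\overline{u^{\mathbf C}}$.

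**Step 4: cancellation.** Let $W'$ be the Weyl group of $\Phi_C\cap\Phi_\tau$. Split the inner sum in (5) into cosets $W'w_1$.

The value $\theta_{w,\tau}(g_s)$ is constant on each coset. Indeed, replacing $w$ by $s_\alpha w$, with $\alpha\in\Phi_C\cap\Phi_\tau$, changes $\xi\circ wF$ by an integer multiple of $\alpha\circ wF$, which is trivial at $g_s$.

The map $wF$ acts on $\mathfrak X_{\mathbb C}$ as $q\gamma_w$ with $\gamma_w$ of finite order, and
$$\frac1{|T_w|}=q^{-\dim\mathbf T}\sum_{j\ge0}q^{-j}\,\mathrm{tr}(\gamma_w\mid\mathrm{Sym}^j\mathfrak X_{\mathbb C}).$$
Insert this in (5). Let $J$ be the least $j$ that contributes on some coset. Then $\phi\otimes\psi\otimes\mathrm{Sym}^J$ has a nonzero $W'$-invariant, for some $\phi$ and $\psi$ as in Step 3.

Put $\mathcal A=\mathcal A(\phi)$ and $\mathcal B=\mathcal A(\psi\otimes\mathrm{sgn})$. By (4),
$$\phi\subseteq\mathbb C[W_\tau/W(\mathcal A)],\qquad\psi\subseteq\mathbb C[W_C/W(\mathcal B)]\otimes\mathrm{sgn}.$$
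So there is a nonzero $W'$-equivariant function from pairs of cosets to $\mathrm{Sym}^J\otimes\mathrm{sgn}$. Translate $\mathcal A$ by $W_\tau$ and $\mathcal B$ by $W_C$ so that it is nonzero at the base point. Its value there is a polynomial of degree $J$ that is negated by the reflection in every root of $\Phi(\mathcal A)\cap\Phi(\mathcal B)$. It is therefore divisible by each of these roots, and
$$2J\ge|\Phi(\mathcal A)\cap\Phi(\mathcal B)|.$$

Let $z'_{ij}=|A_i\cap B_j|/n$, where $A_i$ and $B_j$ are the blocks. Applying (3) to the common refinement gives $q^{2J_0}\approx|G|^{\|z'\|^2}$, where $J_0=\frac12|\Phi(\mathcal A)\cap\Phi(\mathcal B)|\le\min(J,n^2)$. Moreover
$$\sum_{j\ge J_0}q^{-j}\dim\mathrm{Sym}^j\le q^{-J_0}\,2^{\dim\mathbf T}\dim\mathrm{Sym}^{J_0}\lesssim q^{-J_0}.$$
Hence $|\chi^\sharp(g)|^2\lesssim|C_G(g)|\,|G|^{-\|z'\|^2}$.

By Step 2, after padding with zeros, $\pi(g)=\lambda(\mathcal B)\Delta$ for a doubly stochastic matrix $\Delta$. Take $z=z'\Delta$. It has row sums $\lambda(\mathcal A)$ and column sums $\pi(g)$, and $\|z\|\le\|z'\|$. Now use (6). ∎

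**Corollary 5.** *Let $K\le G$ have index $\lesssim1$, and let $\chi\in\mathrm{Irr}(K)$.*

*(a) Fix $m$. Let $X\subseteq G$ be a union of sets $\mathbf O^F$, with $\mathbf O$ a class of $\mathbf G$. Suppose that each $g\in X$ has $\mathrm{rank}(g^m-\zeta)\le2$ for some scalar $\zeta$. Then*
$$|\chi[X\cap K]|\lesssim|G|^{1-1/m}\chi(1)^{1/m}.$$

*(b) If $s=s(\chi)\le2/7+o(1)$, then $\|\chi\|_4^4:=|K|^{-1}\sum_{g\in K}|\chi(g)|^4\lesssim|G|^{3s^2}$.*

*Proof.* The character $\Theta=\mathrm{Ind}_K^G\chi$ has $\lesssim1$ constituents, each of degree $\approx\chi(1)$. We have $\chi[X\cap K]=\Theta[X]/|G:K|$. The fourth moment of a character is the dimension of a space of invariants, so it does not decrease when constituents are added. Thus $\|\chi\|_4^4\le|G:K|\,\|\Theta\|_4^4$. We may therefore assume $K=G$.

(a) For $g\in X$, some $m$ entries of $\pi(g)$ have sum at least $1-2/n$. Cauchy–Schwarz in each row of $z$ gives $\|z\|^2\ge\|\lambda\|^2/m-o(1)$. Likewise $|C_G(g)|\gtrsim|G|^{1/m}$. By (B) and Proposition 4,
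$$|\chi[X]|=|\chi^\sharp[X]|\lesssim\max_{g\in X}|G|\,|C_G(g)|^{-1/2}\,|G|^{-(1-2s(\chi))/2m}\lesssim|G|^{1-1/m}\chi(1)^{1/m}.$$

(b) The regular character is uniform. By (C), so is its component $\Pi=\sum\chi'(1)\chi'$, where $\chi'$ runs over the family of $\chi$. Hence $\Pi=\sum\chi'(1)\chi'^\sharp$, and
$$\|\chi\|_4\le\|\Pi\|_4/\chi(1)\lesssim\max_{\chi'}\|\chi'^\sharp\|_4.$$
By (A) and Proposition 4, it suffices to prove $\|\pi\|^2-2\|z\|^2\le3s^2+o(1)$ for the matrices $z$ that occur.

Put $L=\|\lambda\|^2$, so $L\ge1-2s-o(1)>0.41$. Let $\lambda_1$ be the largest row sum. From $\pi_j^2\le2z_{1j}^2+2(\pi_j-z_{1j})^2$ we get
$$\|\pi\|^2-2\|z\|^2\le2\sum_{\substack{i,i'\ge2\\ i\ne i'}}\sum_jz_{ij}z_{i'j}\le2\sum_{\substack{i,i'\ge2\\ i\ne i'}}\lambda_i\lambda_{i'}=2\bigl((1-\lambda_1)^2+\lambda_1^2-L\bigr).$$
We have $L\le\lambda_1\le\sqrt L$ and $L+\sqrt L\ge1$, so the right side is largest at $\lambda_1=\sqrt L$. There it equals
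$$\frac{2(1-L)^2}{(1+\sqrt L)^2}\le\tfrac34(1-L)^2\le3s^2+o(1).\qquad∎$$

## 4. Proofs of Theorems 2 and 3

Apply Corollary 5(a) with $K=G'$ and $X=\{g:g^m\text{ is scalar}\}$. It bounds $\chi[X_m]$, and for trivial $\chi$ it gives $|X_m|\lesssim|S|^{1-1/m}$.

For the reverse inequality, $G'$ contains a subgroup $SL_k(q)$ acting either naturally or as natural $\oplus$ dual $\oplus$ trivial, the trivial part having dimension at most 2. In it take a permutation matrix with an even number of $m$-cycles and fewer than $2m$ fixed points. Its profile has $m$ entries, each $1/m+O(1/n)$. By (A) its class has size $\approx|G|^{1-1/m}$. Therefore
$$|X_m|\approx|S|^{1-1/m},\qquad E\approx|S|^{\mu+1},\qquad|\chi[X_m]|\lesssim|X_m|\,\chi(1)^{1/m}\quad(\chi\in\mathrm{Irr}S).\tag7$$
The bounds for $X_m$, and Theorem 3, are trivial for $m=\infty$.

**Lemma 6.** *For every $\varepsilon>0$ there is $\delta>0$ such that, for large $n$, every product $\Theta$ of irreducible characters of $S$ with $\Theta(1)\le|S|^\delta$ satisfies $\nu(\Theta)\le2\Theta(1)^\varepsilon$.*

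*Proof.* Take $\delta_0$ from (E) for $\varepsilon/2$, and put $\delta=\delta_0/4$. The elements with centralizer larger than $|S|^{\delta_0}$ have density at most $\mathrm{cl}(S)|S|^{-\delta_0}\le|S|^{-2\delta}$. Hence $\langle\Theta,\Theta\rangle\le\Theta(1)^\varepsilon+1$. ∎

*Proof of Theorem 3.* Let $\chi$ be nontrivial, and take $\delta$ from Lemma 6. If $\chi(1)\ge|S|^{\delta/2}$, then (7) suffices.

Otherwise choose $j\ge1$ with $|S|^{\delta/2}\le D:=\chi(1)^{2j}\le|S|^\delta$, and put $\Theta=(\chi\bar\chi)^j$. By Jensen's inequality, (7) and Lemma 6,
$$\bigl(|\chi[X_m]|/|X_m|\bigr)^{2j}\le\Theta[X_m]/|X_m|\le|S|^{o(1)}\nu(\Theta)D^{1/m}\le D^{1/m+2\varepsilon}.$$
Take $2j$-th roots and rename $\varepsilon$. ∎

*Proof of Theorem 2.* Use (1) with $f_i$ the indicator function of $X_{m_i}$. The trivial character contributes $E$. By Theorem 3 and (F), the others contribute at most
$$E\sum_{\chi\ne1}\chi(1)^{-\mu+d\varepsilon}\le2E\,q^{-(n/2-1)(\mu-(d+1)\varepsilon)}.$$
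Take $\varepsilon$ small. ∎

## 5. Projective similitude groups and their extensions

In this section $P$ is the full projective similitude group of a linear, unitary, symplectic or orthogonal space $U$ of dimension $k=\Theta(n)$. Write $P=\mathbf P^F$, where $F$ has parameter $q_1=q^{\Theta(1)}$.

**Lemma 7.** *For each $m$ there is a class function $f\ge0$ on $P$ such that $f(x)\ge1$ whenever $x^m=1$, and*
$$|\chi[f]|\lesssim|P|^{1-1/m}\chi(1)^{1/m}\qquad(\chi\in\mathrm{Irr}P).$$
*Consequently $|\mathrm{Hom}(\Gamma,P)|\lesssim|P|^{\mu+1}$.*

*Proof.* For $m=\infty$ take $f=1$. Otherwise we choose $K\le G$ of index $\lesssim1$ and a surjection $K\to P$ with kernel of order $\lesssim1$.

Take $K=G$, the group of §2 for $U$, unless $U$ is orthogonal of even dimension. In that case take $G$ for the space $U\perp H$, with $H$ a hyperbolic plane, and let $K$ be the stabilizer of $U$. It maps onto $P$ because $H$ has proper and improper similitudes with every multiplier.

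Let $f(x)$ count the preimages $g\in K$ of $x$ such that $\mathrm{rank}(g^m-\zeta)\le2$ for some scalar $\zeta$. Apply Corollary 5(a). The last assertion follows from (1) and $\mathrm{cl}(P)\lesssim1$. ∎

Now let $A=\langle P,\sigma\rangle\le\mathrm{Aut}(P)$, where $|A:P|=t$ is a fixed prime and one of the following holds.

- **Field type.** $\sigma$ is a Frobenius map of $\mathbf P$ with parameter $q_1^{1/t}$ that commutes with $F$, and $\sigma^t$ equals $F$ followed by conjugation by an element of $P$.
- **Graph type.** $t=2$, $P$ is $PGL_k(q_1)$ or $PGU_k(q_1)$, and $\sigma$ is the inverse transpose.

**Lemma 8.** *Let $g\in P$, $y\in\{1,g\}$ and $e=\pm1$. The number of $x\in P\sigma$ with $x^t=y$ and $xgx^{-1}=g^e$ is $\lesssim|C_P(g)|^{1-1/t}$.*

*Proof.* Let $\mathbf C=C_{\mathbf P}(g)^\circ$. The solutions lie in $\lesssim1$ cosets of $\mathbf C^F$. So we fix a solution $x$ and count the $c\in\mathbf C^F$ with $(cx)^t=x^t$.

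*Field type.* The element $x$ acts on $\mathbf C$ as a Frobenius map $F_x$ with $F_x^t=F$. By Lang's theorem $c=b^{-1}F_x(b)$ for some $b\in\mathbf C$, and the condition becomes $b\in\mathbf C^F$. The count is $|\mathbf C^F|/|\mathbf C^{F_x}|$, and (A) applies.

*Graph type.* Let $\mathcal E\subseteq M_k(\overline{\mathbb F}_q)$ be the centralizer algebra of an $F$-fixed lift $\tilde g$ of $g$. Let $\mathcal J$ be its radical and $\bar{\mathcal E}=\mathcal E/\mathcal J$. The element $x$ acts as $\vartheta(a)=(a^\dagger)^{-1}$, where $\dagger$ is an anti-automorphism of the matrix algebra and $\vartheta$ commutes with $F$. The hypotheses show that $\dagger$ preserves $\mathcal E$ and has square 1 there. Each $c$ lifts to some $a\in(\mathcal E^\times)^F$ with $a^\dagger=\kappa a$, where $\kappa=\pm1$. Fix $\kappa$.

Let $p_i\in\mathcal E$ be the projections of a decomposition into cyclic $\tilde g$-modules. Then $\mathcal E=\bigoplus p_i^\dagger\mathcal Ep_j$, and $\dagger$ interchanges the $(i,j)$ and $(j,i)$ summands. By cyclicity, the diagonal summands have total dimension at most $k$. The same statements hold in $\bar{\mathcal E}$.

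It follows that $\{a\in\mathcal E:a^\dagger=\kappa a\}$ has dimension at most $(\dim\mathcal E+k)/2$. Its image in $\bar{\mathcal E}$ contains all $b+\kappa b^\dagger$, so has dimension at least $(\dim\bar{\mathcal E}-k)/2$. The nonempty fibres over $\bar{\mathcal E}^\times$ are therefore affine spaces of dimension at most $\frac12\dim\mathcal J+k$. An affine space of dimension $l$ has $q_1^l$ rational points for any $\mathbb F_{q_1}$-structure. So each fibre has $\lesssim q_1^{\dim\mathcal J/2}$ points fixed by $F$.

Finally, the image $\bar a$ satisfies $(\bar a\vartheta)^2=\kappa$ in $H=(\bar{\mathcal E}^\times)^F\rtimes\langle\vartheta\rangle$. By the Frobenius–Schur formula, an element of $H$ has at most
$$\sum_{\chi\in\mathrm{Irr}H}\chi(1)\le(\mathrm{cl}(H)|H|)^{1/2}\lesssim q_1^{\dim\bar{\mathcal E}/2}$$
square roots. Multiplying the two bounds proves the lemma. ∎

**Lemma 9.** *Let $m$ be finite and $X=\{x\in A\setminus P:x^m=1\}$. Let $\chi\in\mathrm{Irr}(A)$ have degree $|P|^s$. Then $|\chi[X]|\lesssim|P|^{1-1/m+e}$ for each of the following values of $e$:*
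$$\text{(i) } s;\qquad\text{(ii) }\frac1{4m}+\frac{3s^2}4\ \text{ if } s\le\frac27;\qquad\text{(iii) }\frac1{2m};\qquad\text{(iv) }\frac s2\ \text{ if } m=2.$$

*Proof.* We may assume $t\mid m$. Power maps prime to $|A|$ show that all nontrivial cosets of $P$ contain equally many elements of $X$.

If $y\in P$ and $y^{m/t}=1$, then Lemma 7, applied to the trivial character, gives $|C_P(y)|\gtrsim|P|^{t/m}$. Sum Lemma 8, with $g=y$ and $e=1$, over the classes of such $y$:
$$|X|\lesssim\max_y|P|\,|C_P(y)|^{-1/t}\lesssim|P|^{1-1/m}.$$
This gives (i), and (iii) follows by Cauchy–Schwarz.

Restriction to $P$ does not decrease $\|\chi\|_4$, and $\chi|_P$ has at most $t$ constituents. So Corollary 5(b), applied to the group $K$ of Lemma 7, gives $\|\chi\|_4^4\lesssim|P|^{3s^2}$ for $s\le2/7$. Hölder's inequality gives (ii).

For (iv), let $N(g)$ count the pairs $(x,x')\in X^2$ with $xx'=g$. Each such $x$ inverts $g$, so $N(g)\lesssim|C_P(g)|^{1/2}$ by Lemma 8. Therefore
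$$\frac1{|A|}\sum_\chi\frac{|\chi[X]|^4}{\chi(1)^2}=\sum_{g\in P}N(g)^2\lesssim|P|.\qquad∎$$

**Proposition 10.** *There is $c=c(\Gamma,t)>0$ such that $|\mathrm{Hom}(\Gamma,A)|\lesssim|P|^{1+t\mu-c}$.*

*Proof.* If some $m_i=\infty$, then $\Gamma$ is a free product of cyclic groups. Lemmas 7 and 9, applied to the trivial character, then give the bound $|P|^{\mu+1}$. So assume all $m_i$ are finite.

Fix the set of generators $x_i$ that map outside $P$, and call them *outer*. Call an outer generator *bad* if $m_i\ge3$. Let $\ell$ be the number of bad generators, and put $\beta=\sum_{\rm bad}1/m_i$.

Apply (1) in $A$. For an inner generator use the function of Lemma 7, averaged under $A$ and extended by zero. For an outer involution use Lemma 9(iv). For a bad generator use the least applicable exponent $e_{m_i}(s)$ among (i)–(iii). The count is then $\lesssim|P|^{\mu+1+\sup\Lambda}$, where
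$$\Lambda(s)=\sum_{\rm bad}e_{m_i}(s)-(\beta+\mu)s,\qquad0\le s\le1.$$
We must show that $\sup\Lambda<(t-1)\mu$. This is clear if $\ell=0$.

Suppose first that $(v,d)\ne(0,3)$. Then $\mu>0$ forces $v+d/2\ge2$, so $\mu\ge\sum(1/2-1/m_i)\ge\ell/6$. For $m\ge3$,
$$\min(s,1/2m)-s/m\le(m-1)/2m^2\le1/9.$$
Hence $\Lambda\le\ell/9<\mu$.

Now let $\Gamma$ be a triangle group. There are two or three outer generators, and exactly two if $t=2$. Their orders $m_i$ are divisible by $t$. The three bounds for $\Lambda$ are
$$\Lambda_1=(\ell-\beta-\mu)s,\qquad\Lambda_2=\tfrac\beta4+\tfrac{3\ell}4s^2-(\beta+\mu)s\quad(s\le\tfrac27),\qquad\Lambda_3=\tfrac\beta2-(\beta+\mu)s.$$

*The case $\ell\ge2$.* If $\ell=3$ then $\beta+\mu=1$. If $\ell=2$ then $\beta+\mu=1-1/m$, where $m$ is the order of the inner generator. In both cases $\beta+\mu>3\ell/14$. So $\Lambda_2<\beta/4$ on $(0,2/7]$ and $\Lambda_3<\beta/4$ on $[2/7,1]$. Using $\Lambda_1$ near $0$, we are done whenever $\beta\le4(t-1)\mu$.

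For odd $t$ it suffices that $9\beta\le8(\beta+\mu)$, and this always holds:

- if $\ell=3$, then $\beta\le5/6$;
- if $\ell=2$, then $\beta\le2/3$, $1/2$ or $4/9$ according as $m\ge4$, $m=3$ or $m=2$.

For $t=2$ the condition is $5\beta\le4(1-1/m)$. It fails only for outer orders $4,6$ and $m=2$.

*The case $\ell=1$.* Then $t=2$, the outer orders are $2$ and an even number $b\ge4$, and $\Lambda=e_b(s)-(1/2-1/m)s$. Increasing $b$ or $m$ does not increase $\Lambda$, and it increases $\mu$. So it suffices to treat $(b,m)=(4,5),(6,4),(8,3)$.

Four cases remain. In each, use $\Lambda_1$ on $[0,s_1]$, $\Lambda_2$ on $[s_1,s_2]$ and $\Lambda_3$ on $[s_2,1]$. By convexity only the endpoints need checking.

| outer orders | inner order | $s_1$ | $s_2$ | bound for $\Lambda$ | $\mu$ |
|---|---|---|---|---|---|
| 2, 4 | 5 | 1/15 | 4/15 | 7/150 | 1/20 |
| 2, 6 | 4 | 0 | 1/5 | 1/24 | 1/12 |
| 2, 8 | 3 | 0 | 1/5 | 1/32 | 1/24 |
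| 4, 6 | 2 | 1/19 | 4/15 | 0.083 | 1/12 |

In every row the bound is less than $\mu$. ∎

## 6. Subspace stabilizers

Let $M<S$ have index $\omega$. For $\psi\in\mathrm{Irr}(M)$ put $D_\psi=\omega\psi(1)$. We use the identity
$$\psi[X_m\cap M]=\omega^{-1}(\mathrm{Ind}_M^S\psi)[X_m].\tag8$$

**Proposition 11.** *Let $0<\varepsilon<\mu/(5d+6)$, and take $\delta$ from Lemma 6. Suppose that $\omega\le|S|^{\varepsilon\delta}$ and $|M\backslash S/M|\le\omega^\varepsilon$. Then, for large $n$,*
$$\omega\,|\mathrm{Hom}(\Gamma,M)|\le2^{d+2}E\,\omega^{-\mu+(5d+6)\varepsilon}.$$

*Proof.* Let $\rho=\mathrm{Ind}_M^S1$, so $\nu(\rho)\le\omega^\varepsilon$. For every $\chi\in\mathrm{Irr}(S)$,
$$\nu(\chi\rho)\le2(\omega\chi(1))^{2\varepsilon}.\tag9$$
If $\omega\chi(1)\le|S|^\delta$, this follows from Lemma 6. Otherwise $\nu(\chi\rho)\le\langle\chi\rho,\chi\rho\rangle\le\omega^2\le|S|^{2\varepsilon\delta}$, which suffices.

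Assign to each $\psi\in\mathrm{Irr}(M)$ a constituent $\chi$ of $\mathrm{Ind}\,\psi$. Then $\omega\chi(1)\le D_\psi^2$, and $\mathrm{Ind}\,\psi$ is contained in $\mathrm{Ind}\,\mathrm{Res}\,\chi=\chi\rho$. By (8), (9) and Theorem 3,
$$|\psi[X_m\cap M]|\le2\,\omega^{-1}|X_m|\,D_\psi^{1/m+5\varepsilon}.$$
Formula (1) in $M$ now gives
$$\omega\,|\mathrm{Hom}(\Gamma,M)|\le2^dE\sum_\psi D_\psi^{-\mu+5d\varepsilon}.$$

At most $\langle\chi|_M,\chi|_M\rangle=\langle\chi\rho,\chi\rangle\le\nu(\chi\rho)$ characters $\psi$ are assigned to a given $\chi$. So (9) and (F) give
$$\sum_\psi D_\psi^{-6\varepsilon}\le2\sum_\chi\chi(1)^{-\varepsilon}\le4.$$
Since $D_\psi\ge\omega$, the result follows. ∎

Let $V$ be the natural module. Subgroups of $S$ act on it through their preimages in $G'$. In the linear case every subspace counts as totally singular.

**Proposition 12.** *Let $M$ be the stabilizer of a nonzero proper totally singular subspace $U$. Let $h$ be the number of homomorphisms $\Gamma\to M$ that are irreducible on $U$. Then $\omega h\lesssim E\,\omega^{-\mu}$.*

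*Proof.* Let $M=R\rtimes L$ be a Levi decomposition. There is a central subgroup $Z$ of $R$, normal in $M$, with $R/Z\cong\mathrm{Hom}(U',U)$. In the linear case $U'=V/U$ and $Z=1$. Otherwise $U'=U^\perp/U$, and the dual of $Z$ is the space of hermitian, quadratic or alternating forms on $U$, for unitary, symplectic or orthogonal $S$ respectively.

Fix a homomorphism $\Gamma\to L$ that is irreducible on $U$. Choose lifts of the generators to $M$ uniformly, subject only to $x_i^{m_i}=1$. We claim that
$$\Pr(r=1)\lesssim1/|R|.\tag{10}$$
The argument follows Scott's lemma [Sc].

The distribution is invariant under left-multiplying the $y_j$ by elements of $R$ and conjugating the $x_i$ by elements of $R$. On a layer $N=R/Z$ or $N=Z$, these operations change $r$ by a linear map $N^{v+d}\to N$ that depends only on the images in $L$. Each component of the map is an initial segment of $r$ times one of the following:

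- $1-x_i$, for a letter $x_i$;
- $1+y$, for a square $y^2$;
- $1-yy'y^{-1}$ or $y-[y,y']$, for a commutator $[y,y']=yy'y^{-1}y'^{-1}$.

Reading $r$ from left to right, we see that a functional killing the image is fixed by every generator, except that it is negated by the $y_j$ in the non-oriented case.

There are only $q^{O(n)}$ such functionals. Since $U$ is irreducible, a linear or semilinear map from $U$ that is equivariant up to these signs is determined by the image of one nonzero vector. This covers $\mathrm{Hom}(U,U')$ and the bilinear and hermitian forms. Also, at most $q^n$ quadratic forms have a given polarization.

So on each layer the image has index $\lesssim1$. Apply this first modulo $Z$. Then condition on the lifts modulo $Z$ and apply it to $Z$. This proves (10).

For $l\in L$ put $f_i(l)=|X_{m_i}\cap Rl|$. For $\psi\in\mathrm{Irr}(L)$, inflated to $M$, we have $\psi[f_i]=\psi[X_{m_i}\cap M]$. Harish-Chandra theory gives $\nu(\mathrm{Ind}_M^S\psi)\le|W|\lesssim1$. So (7) and (8) give
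$$|\psi[f_i]|\lesssim\omega^{-1}|X_{m_i}|\,D_\psi^{1/m_i}.$$
By (10) and formula (1) in $L$,
$$\omega h\lesssim\omega\,|R|^{v-1}|L|^{v-1}\sum_{\psi\in\mathrm{Irr}L}\frac{\prod_i|\psi[f_i]|}{\psi(1)^{v+d-2}}\lesssim E\sum_{\psi\in\mathrm{Irr}L}D_\psi^{-\mu}\lesssim E\,\omega^{-\mu}.\qquad∎$$

## 7. Proof of Theorem 1

By Theorem 2, $|\mathrm{Hom}(\Gamma,S)|\ge E/2$. A subgroup of index $\omega$ has at most $\omega$ conjugates. Fix a small $\varepsilon>0$, and take $\delta$ from Lemma 6.

A minimal invariant subspace of a reducible subgroup is totally singular, nondegenerate, or a nonsingular 1-space of an orthogonal space in characteristic 2. There are $O(n)$ orbits of such subspaces.

**Stabilizers of small index.** Let $M$ stabilize such a subspace, of dimension or codimension $k\le\eta n$. For small $\eta$ we have $q^{kn/2}\le\omega\le q^{3kn}$.

By Witt's theorem, the orbit of a $2k$-tuple of vectors under the isometry group is determined by its linear relations and the values of the forms on it. The group $G'$ has index $q^{O(1)}$ in the isometry group. Passing to annihilators or orthogonal complements when the codimension is small, we get $|M\backslash S/M|\le q^{O(k^2)}$.

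We include here $M=O_n^\pm(q)<Sp_n(q)$ for even $q$. In this case $\omega\le q^n$. Moreover $|M\backslash S/M|\le q+1$, since the quadratic forms with a given polarization are parametrized $M$-equivariantly by $V$.

Fix $\eta$ so small that Proposition 11 applies to all these subgroups. By (F), together they account for a proportion at most
$$O(n)\,q^{-(n-3)(\mu-(5d+6)\varepsilon)}\tag{11}$$
of all homomorphisms.

We now show that each remaining conjugacy class of subgroups accounts for $\lesssim E|S|^{-c}$ homomorphisms, where $c>0$ depends only on $\Gamma$ and $\eta$. This suffices, because $S$ has $O(n^6+n\log\log 4q)\lesssim1$ classes of maximal subgroups [GLT2, Theorem 6.3].

**Other reducible homomorphisms.** Let $U$ be a minimal invariant subspace, with dimension and codimension greater than $\eta n$. Its stabilizer $M$ has index $\omega\ge|S|^{c'}$ for some $c'=c'(\eta)>0$.

If $U$ is totally singular, Proposition 12 applies. If $U$ is nondegenerate, then $M$ maps to the product of the projective similitude groups of $U$ and $U^\perp$, with kernel order and image index both $\lesssim1$. Lemma 7 gives $|\mathrm{Hom}(\Gamma,M)|\lesssim|M|^{\mu+1}$, so the class accounts for
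$$\lesssim\omega\,|M|^{\mu+1}\approx E\,\omega^{-\mu}\tag{12}$$
homomorphisms. Here and below, a kernel of order $\lesssim1$ increases the count by a factor $\lesssim1$.

**Irreducible homomorphisms.** Let the image lie in a maximal subgroup $M$. If $|M|\le|S|^{\mu/2(v+d)}$, the trivial bound $\omega|M|^{v+d}\le|S|^{1+\mu/2}$ suffices.

Otherwise we use Aschbacher's theorem, the structure of the geometric subgroups, and Liebeck's order bound [KL, Theorem 1.2.1, Chapter 4, Theorem 5.2.4]. Subgroups in the classes $\mathcal C_6$, $\mathcal C_7$ and $\mathcal S$ have order $\lesssim1$, so they do not occur. In the other classes, the lower bound on $|M|$ bounds the number of summands, the field degree, or the dimension of the smaller tensor factor. Three cases remain. In each, $P$ denotes a projective similitude group as in §5.

1. *$M$ lies in $\mathcal C_4$, $\mathcal C_5$ or $\mathcal C_8$, and is not $O_n^\pm(q)<Sp_n(q)$.* Then $M$ maps to some $P$ with kernel of order $\lesssim1$, and $|M|\approx|P|\lesssim|S|^{1/2}$. Lemma 7 gives (12).

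2. *$M$ lies in $\mathcal C_2$ and permutes $t\ge2$ summands, which are nondegenerate if there is a form.* Then $M$ maps to $P\wr S_t$ with kernel of order $\lesssim1$, and $|M|\approx|P|^t\approx|S|^{1/t}$.

   By irreducibility, $\Gamma$ is transitive on the summands. There are boundedly many such actions. The stabilizer $\Gamma_1$ of a summand is a Fuchsian group with $\mu(\Gamma_1)=t\mu$. By Lemma 7, the number of homomorphisms to $P\wr S_t$ inducing a given action is
   $$|P|^{t-1}|\mathrm{Hom}(\Gamma_1,P)|\lesssim|P|^{t(\mu+1)}.$$
   Again (12) holds.

3. *$M$ lies in $\mathcal C_3$, for a field extension of prime degree $t$; or $M$ lies in $\mathcal C_2$ and stabilizes a pair of complementary totally singular subspaces, with $t=2$.* Then $M$ maps to a group $A$ as in §5 with kernel of order $\lesssim1$, and $|M|\approx|P|\approx|S|^{1/t}$.

   The graph type occurs for $GL_{n/2}(q).2$ and $GU_{n/2}(q).2$ in symplectic and orthogonal groups. All other cases have field type. By Proposition 10,
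   $$\omega\,|\mathrm{Hom}(\Gamma,M)|\lesssim|P|^{t-1}|P|^{1+t\mu-c}\approx E\,|S|^{-c/t}.$$

The proportion of non-surjective homomorphisms is therefore at most (11) plus $|S|^{-c+o(1)}$ for some fixed $c>0$. Since $|S|=q^{\Theta(n^2)}$ and $\varepsilon$ was arbitrary, Theorem 1 follows. ∎
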